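\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage,algorithm,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Ber}{Ber}

\title{Solving sparse systems of quadratic equations without incoherence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the recovery of a rank $r$ matrix $M\in\R^{n\times n}$ from random quadratic measurements whose sensing vectors have at most two nonzero entries. This is the sparsest form of covariance sketching, and it amounts to matrix completion. Existing guarantees for efficient exact recovery require $M$ to be incoherent, or to satisfy a similar analytic condition.

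We show that no such condition is needed. For \emph{every} rational matrix, one polynomial-time algorithm recovers $M$ exactly as soon as the sampling rate exceeds, by a factor $C\log^3 n$, the rate below which the samples fail to determine $M$. In particular, $Cnr\log^3n$ random entries suffice for every rank $r$ matrix whose $r\times r$ minors are nonzero, whatever its coherence and condition number. The main step is a descent method for a log-determinant potential which learns a weight for each row and column. We prove that wherever this method stops, it is accurate outside a small set of rows and columns. For positive semidefinite matrices with known diagonal, a single semidefinite feasibility problem suffices.
\end{abstract}

\section{Introduction}

Let $M$ be an unknown symmetric $n\times n$ matrix of rank $r$, seen only through measurements $a^TMa$. In covariance sketching, $M$ is the covariance of a data stream, and each measurement is a running average of $(a^Tx)^2$ over the incoming vectors $x$. The cost of storing $a$, and of every update, is the number of nonzero entries of $a$. White, Sanghavi and Ward \cite{WSW} motivate their analysis of gradient descent by this example, and they name matrix completion as a problem to which such an analysis should extend. Their rank $r$ theory needs dense Gaussian vectors, however. The convex guarantees of \cite{CCG,KRT} and the later nonconvex guarantees of \cite{LMCC,McR} also concern dense vectors.

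The sparsest sensing vectors that can work have two nonzero entries. Measuring with $e_i$, $e_j$ and $e_i+e_j$ reveals $M_{ij}$. Dropping symmetry, we are led to the system of quadratic equations
\[
u_i^Tv_j=M_{ij},\qquad (i,j)\in\Omega,
\]
in unknowns $u_i,v_j\in\R^r$, where $\Omega$ contains each pair independently with probability $p$. Some matrices, such as $e_1e_1^T$, are not determined by these equations unless $p$ is of order one. The natural question is therefore: whenever the equations determine $M$, can $M$ be computed efficiently?

Since the work of Cand\`es and Recht \cite{CR}, the standard answer has assumed \emph{incoherence}: the leverage scores of the row and column spaces are at most $\mu r/n$. Nuclear norm minimization then succeeds once $p\gtrsim \mu r\log^2 n/n$ \cite{Chen}, with a further logarithmic improvement in \cite{DC}. These bounds say nothing when $\mu r$ is comparable to $n$. Yet generic matrices are determined by $O(n(r+\log n))$ entries \cite{KTT,PBN}, and generic matrices can be arbitrarily coherent. Coherent matrices can be completed if the sampling is adaptive or is biased by the leverage scores \cite{KS,CBSW}. For uniform sampling, row reweighting has been proposed as a practical remedy \cite{WZZ}. Guarantees for expander patterns either assume incoherence \cite{BJ} or give an error that does not tend to zero \cite{HSS}, and for worst-case patterns the problem is hard \cite{HMRW}.

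The closest earlier result is due to Kelner, Li, Liu, Sidford and Tian \cite{KLLST}. They approximate an arbitrary low-rank matrix on $99\%$ of its rows and columns from about $nr^{1+o(1)}$ entries. Their sample size grows with the number of digits of accuracy, and their passage to the full matrix assumes an analytic regularity condition on the singular subspaces. To our knowledge, no polynomial-time algorithm was known to complete all generic matrices exactly from $n\,\mathrm{poly}(r,\log n)$ uniformly random entries.

In this paper we answer the question above, up to logarithmic factors, for every matrix. We replace coherence by a combinatorial parameter $\kappa(M)$ and prove the following:
\begin{itemize}
\item if $p\le\kappa(M)/2$, the samples fail to determine $M$ with probability at least $1/2$, while if $p\ge C\kappa(M)\log^3n$, a polynomial-time algorithm recovers every rational $M$ exactly;
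\item for every real matrix of rank $r$, a descent method reaches the noise level outside $O(r\log^2n/p)$ rows and columns, using one sample set for all matrices and all noise levels;
\item for positive semidefinite $M$ with known diagonal, $p\ge C\kappa(M)\log^2n$ makes $M$ the only positive semidefinite matrix consistent with the measurements.
\end{itemize}

Several ingredients come from elsewhere. The parameter $\kappa$ is the reciprocal of the strength of a matroid, which governs base packing and random spanning \cite{Edm,Kar}. Its relation to leverage scores is a form of the scaling theorems of Barthe and Forster \cite{Bar,For}; see also \cite{HM}. That reweighting a few rows reduces coherence is an idea of Cohen et al.\ \cite{CLM}. Our potential modifies the log-determinant heuristic of Fazel, Hindi and Boyd \cite{FHB}. Our sampling inequality uses level-by-level counting in the spirit of \cite{SST,HR}, and discarding lines with observed errors follows \cite{KLLST}. The new steps are the analysis of stationary points when the weights are learned from the data, and a recursion that halves the unknown part of the rank.

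\section{Main results}

We write $\Omega\sim\Ber(p)$ for the random set above, and $P_\Omega$ for the map that zeroes the entries outside $\Omega$. A \emph{line} is a row or a column. The letters $C,c$ denote positive absolute constants, and $n$ is assumed larger than an absolute constant. Rectangular matrices are covered by padding with zeros.

For $T\subset[n]$, let $\R^T$ be the space of vectors supported on $T$. For a subspace $\cV\subset\R^n$, the number $\dim(\cV\cap\R^T)$ is the dimension lost when the coordinates in $T$ are erased. Define
\begin{equation}\label{eq:kappa}
\kappa(\cV):=\max_{T\ne\emptyset}\frac{\dim(\cV\cap\R^T)}{|T|},
\end{equation}
and let $\kappa(M)$ be the larger of its values on the row space and the column space of $M$. The \emph{leverage scores} of $\cV$ are the diagonal entries of the orthogonal projector onto $\cV$. Their sum over $T$ is at least $\dim(\cV\cap\R^T)$, so
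\[
r/n\le\kappa(M)\le\mu r/n .
\]
Unlike $\mu$, the parameter $\kappa(M)$ is unchanged when lines are multiplied by nonzero numbers. It equals $r/n$ whenever all $r\times r$ minors of $M$ are nonzero.

\subsection{Arbitrary Matrices}

\begin{thm}[Main Theorem]\label{thm:main}
Let $M\ne0$ be an $n\times n$ matrix whose entries are fractions with numerators and denominators at most $q$ in absolute value, and let $\Omega\sim\Ber(p)$.
\begin{enumerate}
\item[(a)] There is a randomized algorithm which is given only $p$, $q$ and the entries on $\Omega$, runs in time polynomial in $n$ and $\log q$, and has the following property. If $p\ge C\kappa(M)\log^3n$, it outputs $M$ with probability at least $1-1/n$.
\item[(b)] If $p\le\kappa(M)/2$, then with probability at least $1/2$ infinitely many matrices of the same rank agree with $M$ on $\Omega$.
\end{enumerate}
\end{thm}

The algorithm is built on a descent method, which also tolerates noise. Suppose $|M_{ij}|\le q$ everywhere, and that we observe $y_{ij}$ with $|y_{ij}-M_{ij}|\le\sigma$ on $\Omega$, where $\sigma>0$. Call a pair $(Z,W)$, with $W=\diag(W_1,W_2)\in\R^{2n\times2n}$, \emph{feasible} if
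\begin{equation}\label{eq:feasible}
|Z_{ij}-y_{ij}|\le\sigma\ \text{ on }\Omega,\qquad |Z_{ij}|\le q\ \text{ off }\Omega,\qquad
\begin{bmatrix}W_1&Z\\Z^T&W_2\end{bmatrix}\succeq0 .
\end{equation}
Algorithm \ref{alg} decreases the nonconvex potential
\[
\log\det(I+D^{-1}W)+\theta\log\det(D/\eta)
\]
over feasible pairs and diagonal matrices $D\succeq\eta I$. The $2n$ diagonal entries of $D$ are indexed by the lines. The classical log-determinant heuristic keeps $D=\eta I$ fixed. Here a line may lower its weight at a price $\theta$.

\begin{algorithm}[t]
\caption{\label{alg}Reweight and Descend.}
\smallskip
\textbf{Input:} Data $y$ on $\Omega$, bounds $\sigma$ and $q$, an integer rank bound $\rho\ge1$, and $\theta>0$.

\smallskip
\textbf{Initialize:} $\eta=\sigma n/\lfloor\sqrt\rho\rfloor$, \ $D=\eta I$, \ $Z=P_\Omega(y)$, \ $W=n(q+\sigma)I$.

\smallskip
\textbf{Descend:} Repeat the following. Put
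\[
B=(D+W)^{-1},\qquad \ell_j=1-D_{jj}B_{jj},\qquad L=\tr(BW),
\]
\[
\cH=\{j:\ell_j>2\theta\},\qquad \cL=\{j:\ell_j<\theta/2,\ D_{jj}>\eta\}.
\]
\begin{enumerate}
\item If $\sum_{j\in\cH}\ell_j+\theta|\cL|>\rho$, double $D_{jj}$ for $j\in\cH$ and halve $D_{jj}$ for $j\in\cL$.
\item Otherwise find a feasible $(Z',W')$ minimizing $\tr(BW')$ up to an additive error $\rho$. If $\tr(BW')\le L-\rho$, replace $(Z,W)$ by $(Z',W')$. If not, stop.
\end{enumerate}
\textbf{Output:} $Z$.
\smallskip
\end{algorithm}

\begin{thm}[Descent]\label{thm:descent}
Suppose that either
\begin{enumerate}
\item[(i)] $\Omega\sim\Ber(p)$ and $\Lambda=C\log^2n$, or
\item[(ii)] the $0/1$ matrix of $\Omega$ is within $\Lambda\ge1$ of $p\mathbf 1\mathbf 1^T$ in operator norm.
\end{enumerate}
Then the following holds, with probability at least $1-n^{-10}$ in case (i), simultaneously for all real $M$ of rank at most $r$, all $\sigma>0$ and all data as above. Algorithm \ref{alg} with $\rho=r$ and $\theta=cp/\Lambda$ stops after $O(n\log(2+q/\sigma))$ steps, and
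\[
\|(Z-M)_{I\times J}\|_F\le C\sigma n
\]
for some sets $I,J\subset[n]$ that each omit at most $Cr\Lambda/p$ indices.
\end{thm}

\noindent We add some comments on these statements.
\begin{enumerate}
\item The sample size does not depend on the accuracy, the bit length or the condition number. These affect only the running time.
\item The sets $I,J$ in Theorem \ref{thm:descent} depend on the unobserved entries and are not part of the output. In case (i), the number of omitted lines is optimal up to the factor $\log^2n$; see \S\ref{sec:examples}.
\item Theorem \ref{thm:main} is a statement about polynomial time, and we make no claim of practical speed. It uses rationality in order to round, and we do not prove a noisy version of it. We do not know the best power of $\log n$.
\end{enumerate}

\subsection{Positive Semidefinite Matrices}

In the setting of \cite{WSW} there is a simpler algorithm, which needs neither weights nor rounding.

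\begin{thm}\label{thm:psd}
Let $M\ne0$ be real and positive semidefinite. Measure $a^TMa$ for all $a=e_i$, and for each $a=e_i+e_j$, $i<j$, independently with probability $p$.
\begin{enumerate}
\item[(a)] If $p\ge C\kappa(M)\log^2n$, then with probability at least $1-Cn^{-c}$ no other positive semidefinite matrix has the same measurements.
\item[(b)] If $p\le\kappa(M)/8$ and the range of $M$ contains no coordinate vector, then with probability at least $3/8$ another positive semidefinite matrix of rank at most $\rank M$ has the same measurements.
\end{enumerate}
\end{thm}

We proceed as follows. In \S\ref{sec:tools} we state three lemmas on rescaling and sampling. In \S\ref{sec:descent} we analyze Algorithm \ref{alg} when part of the row space is already known, which gives Theorem \ref{thm:descent}. Theorem \ref{thm:main} is proved in \S\ref{sec:exact} and Theorem \ref{thm:psd} in \S\ref{sec:psd}. Examples are in \S\ref{sec:examples}, and the lemmas are proved in the Appendix.

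\section{Recovery}

\subsection{Rescaling and Sampling}\label{sec:tools}

The first lemma says that $\kappa$ is, up to a constant, the best coherence that rescaling can achieve.

\begin{lem}\label{lem:scale}
If $\kappa(\cV)\le\kappa$, there is a diagonal matrix $\Gamma$ with entries in $(0,1]$ such that all leverage scores of $\Gamma\cV$ are at most $4\kappa$. Given a rational basis of $\cV$, a rational such $\Gamma$ can be computed in polynomial time.
\end{lem}

In the rest of \S\ref{sec:tools} and in \S\ref{sec:descent}, $\cV$ is a known subspace with orthonormal basis $V\in\R^{n\times d}$ and leverage scores at most $\theta_0$. The case $d=0$, $\theta_0=0$ is allowed. A matrix has \emph{rank at most $\rho$ modulo $\cV$} if it equals $G+KV^T$ for some $K$ and some $G$ of rank at most $\rho$. We write $U_i$ for the $i$th row of a matrix $U$.

Call $\Omega$ \emph{$(p,\Lambda)$-good for $V$} if $|\Omega|\le2pn^2$ and
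\begin{equation}\label{eq:good}
p\|\Delta\|_F^2\le43\|P_\Omega\Delta\|_F^2+\Lambda\big(ab+\theta_0\|K\|_F^2\big)
\qquad\text{whenever }\Delta=UU'^T+KV^T.
\end{equation}
Here $U$ and $U'$ have any number of columns, $a$ is the largest squared norm of a row of $U$ or $U'$, and $b=\max(\|U\|_F^2,\|U'\|_F^2)$.

\begin{lem}\label{lem:sample}
If $V$ is fixed and $p\ge1/n$, then $\Omega\sim\Ber(p)$ is $(p,C\log^2n)$-good for $V$ with probability at least $1-n^{-10}$. A set as in Theorem \ref{thm:descent}(ii) with $\Lambda\le pn$ is $(p,\Lambda)$-good when $d=0$.
\end{lem}

Inequality \eqref{eq:good} is useful only when no row of the factors is too large. The next lemma arranges this for an arbitrary matrix by shrinking a few lines.

\begin{lem}\label{lem:trim}
Let $G=G_0+K_0V^TT_0$, where $\rank G_0\le k$, and $T_0$ is diagonal with entries in $[0,1]$, at most $\beta_0$ of them different from $1$. Let $\beta>0$ satisfy $\theta_0(\beta+\beta_0)\le k/2$. Then there are diagonal matrices $S,T$ with entries in $(0,1]$, each with at most $\beta$ entries different from $1$, and a decomposition
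\[
\widetilde G:=SGT=UU'^T+KV^TT_0T
\]
such that, with $\nu=k+2\sqrt k\|\widetilde G\|_F$ and for all $i,j$,
\[
\|U\|_F=\|U'\|_F,\quad \|U\|_F^2+\sqrt k\|K\|_F\le\nu,\quad
\|U'_j\|^2\le\frac\nu\beta,\quad \|U_i\|^2+\frac{\sqrt k\|K_i\|^2}{\|K\|_F}\le\frac\nu\beta .
\]
The last fraction is read as $0$ if $K=0$. One may also require $S=I$, at the cost of the last inequality.
\end{lem}

\subsection{Descent}\label{sec:descent}

To use the known subspace $\cV$, we make two changes to Algorithm \ref{alg}. In the semidefinite constraint of \eqref{eq:feasible} we replace $Z$ by $Z(I-VV^T)$. We also put
\[
B=\lim_{\omega\to\infty}(D+W+\omega VV^T)^{-1},
\]
where $V$ is padded with $n$ zero rows whenever it acts on $\R^{2n}$. Thus components along $\cV$ are free. For $d=0$ nothing changes. We call line $j$ \emph{raised} if $D_{jj}>\eta$ when the algorithm stops.

\begin{prop}\label{prop:descent}
Let $\Omega$ be $(p,\Lambda)$-good for $V$, let $\theta\le2\cdot10^{-9}p/\Lambda$, and let $\theta_0\le\theta/8$. Let $M$ have rank at most $\rho$ modulo $\cV$. Then Algorithm \ref{alg} stops after $O(n\log(2+q/\sigma))$ steps, and:
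\begin{enumerate}
\item[(a)] at most $C\rho/\theta$ lines are raised;
\item[(b)] there is a matrix $X$ of rank at most $C\rho$ modulo $\cV$ such that $|Z_{ij}-M_{ij}-X_{ij}|\le\eta$ whenever neither row $i$ nor column $j$ is raised;
\item[(c)] $\|(Z-M)_{I\times J}\|_F\le C\sigma n$ for some $I,J$ that each omit at most $C\rho/\theta$ indices.
\end{enumerate}
\end{prop}

\begin{proof}
Write $D=\diag(D_1,D_2)$. For $n\times n$ matrices put $\bar Z=D_1^{-1/2}ZD_2^{-1/2}$, and put
\[
\bar W=D^{-1/2}WD^{-1/2},\qquad \bar V=\sqrt\eta\,D^{-1/2}V .
\]
Let $P$ be the orthogonal projector in $\R^{2n}$ onto the complement of the range of $\bar V$. Define $\widetilde W=P\bar WP$ and $A=P(I+\widetilde W)^{-1/2}P=\diag(A_1,A_2)$. Then $A^2=D^{1/2}BD^{1/2}$ and $A\bar V=0$, and
\begin{equation}\label{eq:A}
A(I+\bar W)A=P,\qquad I-A^2=(I-P)+\widetilde W(I+\widetilde W)^{-1}.
\end{equation}
Moreover $\ell_j=1-\|Ae_j\|^2$ and $L=\tr(A\bar WA)=\tr\widetilde W(I+\widetilde W)^{-1}$. We write $\ell(\cS)=\sum_{j\in\cS}\ell_j$.

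\medskip\noindent\textbf{Step 1: the algorithm stops.} Consider
\[
\Psi=\log\det(I+\widetilde W)+\log\det(\bar V^T\bar V)+\theta\log\det(D/\eta).
\]
The Cauchy--Binet formula and Jensen's inequality give $\log\det(\bar V^T\bar V)\ge-\theta_0\log\det(D/\eta)$. Hence
\begin{equation}\label{eq:psi}
\Psi\ge\log\det(I+\widetilde W)+\tfrac\theta2\log\det(D/\eta)\ge0 .
\end{equation}
The first two terms of $\Psi$ are the limit of $\log\det(I+D^{-1}(W+\omega\eta VV^T))-d\log\omega$ as $\omega\to\infty$. This expression is concave in $W$, and it is concave in $D^{-1}$. Pass to the limit in the two tangent inequalities. Replacing $W$ by $W'$ changes $\Psi$ by at most $\tr(BW')-L$. Multiplying each $D_{jj}$ by $x_j$ changes $\Psi$ by at most
\[
\sum_j\big[\ell_j(x_j^{-1}-1)+\theta\log x_j\big].
\]
A doubled line contributes at most $-\ell_j/7$ to this sum, and a halved line at most $-\theta/7$. So every step lowers $\Psi$ by at least $\rho/7$. Initially $\Psi\le2n\log(1+\sqrt\rho(1+q/\sigma))$, which gives the bound on the number of steps.

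From now on we consider the final state, and we put $k=\rho+2L$. The stopping rules give
\begin{equation}\label{eq:stop}
\ell(\cH)+\theta|\cL|\le\rho,\qquad \tr(BW')>L-2\rho\quad\text{for all feasible }(Z',W').
\end{equation}

\medskip\noindent\textbf{Step 2: few lines are raised.} Let $\mathcal R$ be the set of raised lines. Outside $\mathcal R$ we have $\bar V_j=V_j$. Since $\bar V^T\bar V\preceq I$, it follows that $(I-P)_{jj}\ge\|V_j\|^2$ there. Both sides sum to $d$ over all $j$, so $\sum_{j\in\mathcal R}(I-P)_{jj}\le\theta_0|\mathcal R|$. By \eqref{eq:A},
\[
\tfrac\theta2(|\mathcal R|-|\cL|)\le\ell(\mathcal R)\le L+\theta_0|\mathcal R| .
\]
Together with \eqref{eq:stop}, this gives $|\mathcal R|\le2k/\theta$. Also $|\cH|\le\rho/(2\theta)$.

\medskip\noindent\textbf{Step 3: the error is small outside a few lines.} By feasibility, $\bar Z=FF'^T+K\bar V^T$ for some $K$, with $\widetilde W=\diag(FF^T,F'F'^T)$. Project $F$ and $F'$ onto the eigenspaces of $\widetilde W$ with eigenvalue at most $1$, and call the results $F_s$ and $F_s'$. At most $2L$ eigenvalues exceed $1$, so
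\begin{equation}\label{eq:split}
\bar Z-F_sF_s'^T\ \text{ has rank at most $2L$ modulo the range of $\bar V$.}
\end{equation}
We have $w\le2w/(1+w)$ for $0\le w\le1$. Hence, by \eqref{eq:A}, the row of $F_s$ or $F'_s$ that belongs to line $j$ has squared norm at most $2\ell_j$. Both matrices have squared Frobenius norm at most $2L\le k$ and operator norm at most $1$.

Let $E_1,E_2$ be the diagonal projectors that erase the rows and the columns in $\cH$, and put $\Delta=\bar M-\bar Z$. By \eqref{eq:split}, Lemma \ref{lem:trim} applies to $G=E_1(\Delta+F_sF_s'^T)E_2$ with
\[
T_0=\sqrt\eta\,D_2^{-1/2}E_2,\qquad\beta_0=3k/\theta,\qquad\beta=\epsilon k/\theta,\qquad\epsilon=10^{-6}.
\]
Take $S,T,U,U',K,\nu$ from that lemma, and put $x=\|K\|_F/\sqrt k\le\nu/k$. Then
\[
\widetilde\Delta:=SE_1\Delta E_2T=
\big[\,U,\ x^{-1/2}K,\ SE_1F_s\,\big]\big[\,U',\ -x^{1/2}(I-T_0T)V,\ -TE_2F_s'\,\big]^T+KV^T,
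\]
where the middle blocks are omitted if $K=0$. For these two factors,
\[
a\le\frac\nu\beta+\frac{\theta_0\nu}k+4\theta\le\frac{6\theta\nu}{\epsilon k},\qquad b\le2\nu .
\]
The bound on $b$ uses $\|(I-T_0T)V\|_F^2\le\theta_0(\beta+\beta_0)\le k/2$. Next, $\|\widetilde G\|_F^2\le2\|\widetilde\Delta\|_F^2+2k$, so $\nu^2\le18k(k+\|\widetilde\Delta\|_F^2)$. Therefore
\[
\Lambda(ab+\theta_0\|K\|_F^2)\le\frac{13\Lambda\theta\nu^2}{\epsilon k}\le\frac p2\big(k+\|\widetilde\Delta\|_F^2\big).
\]
On $\Omega$ we have $|\widetilde\Delta_{ij}|\le2\sigma/\eta$, so $\|P_\Omega\widetilde\Delta\|_F^2\le8p\rho$. Now \eqref{eq:good} yields $\|\widetilde\Delta\|_F^2\le k+688\rho$.

Let $\cS$ consist of $\cH$ and the lines shrunk by $S$ or $T$. Let $I,J$ be the rows and columns outside $\cS$, and let $\Delta_0$ equal $\Delta$ on $I\times J$ and zero elsewhere. We have shown that
\begin{equation}\label{eq:err}
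\|\Delta_0\|_F\le27\sqrt k,\qquad|\cS|\le Ck/\theta,\qquad\ell(\cS)\le\rho+4\epsilon k .
\end{equation}

\medskip\noindent\textbf{Step 4: $k\le C\rho$.} Let $Z'$ equal $M$ on $I\times J$ and $Z$ elsewhere. It satisfies the entrywise constraints in \eqref{eq:feasible}, because $M$ and $Z$ both do. Put
\[
N=A_1\bar Z'A_2=A_1FF'^TA_2+A_1\Delta_0A_2 .
\]
There is a feasible pair $(Z',W')$ with $\tr(BW')=2\|N\|_*$. Indeed, write $N=YY'^T$ with $\|Y\|_F^2=\|Y'\|_F^2=\|N\|_*$ and with the columns of $Y'$ in the range of $A_2$. Take $W_1'$ and $W_2'$ to be the Gram matrices of the rows of $D_1^{1/2}A_1^{-1}Y$ and of $(I-VV^T)D_2^{1/2}A_2^{+}Y'$, where $A_2^+$ is the pseudoinverse.

We bound $\|N\|_*$. Let $\Pi=\diag(\Pi_1,\Pi_2)$ be the orthogonal projector onto the span of the vectors $Ae_j$, $j\in\cS$. By \eqref{eq:A}, $\tr(\Pi A\bar WA)+\sum_j\|\Pi Ae_j\|^2=\rank\Pi\le|\cS|$. For $j\in\cS$ we have $\|\Pi Ae_j\|^2=1-\ell_j$. Hence
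\begin{equation}\label{eq:pi}
\tr(\Pi A\bar WA)+\sum_{j\notin\cS}\|\Pi Ae_j\|^2\le\ell(\cS).
\end{equation}
The first term equals $\|\Pi_1A_1F\|_F^2+\|\Pi_2A_2F'\|_F^2$. The matrix $\Delta_0$ vanishes on the lines in $\cS$, and $\|A\|_{op}\le1$. So the inequality $\|YY'^T\|_*\le\|Y\|_F\|Y'\|_F$ and \eqref{eq:pi} give
\[
\max\big(\|\Pi_1N\|_*,\ \|N\Pi_2\|_*\big)\le\sqrt{\ell(\cS)}\,\big(\sqrt L+\|\Delta_0\|_F\big)\le28\sqrt{k\,\ell(\cS)} .
\]
On the other hand, $\bar Z'-\bar M$ is supported on the lines in $\cS$. Thus
\[
(I-\Pi_1)N(I-\Pi_2)=(I-\Pi_1)A_1\bar MA_2(I-\Pi_2).
\]
This matrix has rank at most $\rho$, since $A\bar V=0$, and its Frobenius norm is at most $\|N\|_F\le28\sqrt k$. Adding the three pieces and using \eqref{eq:stop} and \eqref{eq:err},
\[
L-2\rho<2\|N\|_*\le56\sqrt k\,\big(\sqrt\rho+2\sqrt{\rho+4\epsilon k}\big).
\]
It follows that $k\le5\rho+336\sqrt{k\rho}+k/2$, and so $k\le C\rho$.

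Part (a) now follows from Step 2. Part (b) follows from \eqref{eq:split}, because the entries of $F_sF_s'^T$ are at most $1$ in absolute value. For (c), remove the raised lines from $I$ and $J$. On what remains, $M-Z=\eta\Delta_0$, and $\eta\sqrt\rho\le2\sigma n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:descent}]
If $\Lambda>pn$, we may take $I=J=\emptyset$, and only Step 1 is needed. Otherwise combine Lemma \ref{lem:sample} with Proposition \ref{prop:descent} for $d=0$.
\end{proof}

\subsection{Exact Recovery}\label{sec:exact}

Erasing the $C\rho/\theta$ exceptional lines costs at most $C\kappa\rho/\theta$ in rank. When $\theta$ is a large multiple of $\kappa$, one run of the algorithm therefore captures most of the rank that was unknown. We will repeat this until nothing is left. To do so we must control the unknown errors, and for this we use the following lemma.

\begin{lem}\label{lem:block}
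Let $h,k\ge1$ and $\theta_0h\le1/100$. Let $X$ be obtained from a matrix of rank at most $k$ modulo $\cV$ by setting some rows and at most $hk$ columns to zero. Suppose each line of $X$ has at most $h$ entries larger than $\tau$ in absolute value. Then there are sets $T_1,T_2$ of size at most $96hk$ such that $|X_{ij}|\le10kn^2\tau$ for all $(i,j)\notin T_1\times T_2$.
\end{lem}

Fix $M$ as in Theorem \ref{thm:main} and a number $\kappa$ with $\kappa(M)\le\kappa\le1$. Call a pair $(J,\cV)$ a \emph{$\rho$-hint for $M$} if
\begin{itemize}
\item $J\subset[n]$ omits at most $\rho/(4\kappa)$ indices;
\item $\cV\subset\R^J$ and $\kappa(\cV)\le2\kappa$;
\item $M_{[n]\times J}$ has rank at most $\rho$ modulo $\cV$.
\end{itemize}
A hint is given by a basis of fractions with numerators and denominators at most $q^2$.

\begin{prop}\label{prop:round}
Let $1\le\rho\le2n$ be an integer, and let $p_0\ge C_1\kappa\log^2n$ for a large absolute constant $C_1$. From a $\rho$-hint for $M$ and three fresh $\Ber(p_0)$ samples, one can compute in polynomial time a $(\rho/2)$-hint for $M^T$, with probability at least $1-n^{-5}$.
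\end{prop}

\begin{proof}
Take $\theta=cp_0/\log^2n$ with $c$ small enough for Lemma \ref{lem:sample} and Proposition \ref{prop:descent}. By the choice of $C_1$, the ratio $\theta/\kappa$ is as large a constant as we wish.

\medskip\noindent\textbf{Descend.} Compute $\Gamma$ from Lemma \ref{lem:scale}, so that $\Gamma\cV$ has leverage scores at most $\theta_0=8\kappa$. Let $\gamma$ be the smallest diagonal entry of $\Gamma$. Let $M'$ be $M_{[n]\times J}\Gamma$, padded with zero columns. It has rank at most $\rho$ modulo $\Gamma\cV$. The hint is independent of the first sample, so Lemma \ref{lem:sample} applies. Run Algorithm \ref{alg} on $M'$ with the subspace $\Gamma\cV$ and with $\sigma=\gamma/(q^2n^5)$. This takes polynomial time (\S\ref{sec:time}). Delete the raised lines.

\medskip\noindent\textbf{Filter.} Let $\tau=C\sigma n\ge\eta$, with $C$ as in Proposition \ref{prop:descent}(c). Call an entry \emph{wrong} if $|Z_{ij}-M'_{ij}|>\tau$. The wrong entries are covered by $O(\rho/\theta)$ lines.

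Go through the rows in order, using the second sample. If the current row has an observed wrong entry in a surviving column, delete the row and one such column. Then do the same for the columns, using the third sample. The deleted pairs form a matching of wrong entries, so only $O(\rho/\theta)$ lines are deleted.

Put $h=1/\theta$. A line that has at least $h$ wrong entries in surviving lines when its turn comes escapes deletion with probability at most $e^{-p_0h}\le n^{-10}$. So we may assume that every line of the surviving submatrix has at most $h$ wrong entries.

\medskip\noindent\textbf{Round.} Take $X$ from Proposition \ref{prop:descent}(b) and set its deleted lines to zero. Lemma \ref{lem:block} applies with threshold $2\tau$ and $k=C\rho$. It gives sets $T_1,T_2$ of size $O(\rho/\theta)$ such that, on the surviving submatrix and outside $T_1\times T_2$,
\[
|Z_{ij}-M'_{ij}|\le C\sigma n^4<\gamma/(2q^2).
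\]
Let $I_1$ be the set of surviving rows and $J_1$ the set of surviving columns in $J$. We may assume $T_1\subset I_1$. For $(i,j)\in I_1\times J_1$, round $Z_{ij}/\Gamma_{jj}$ to the nearest fraction in $[-q,q]$ with denominator at most $q$. This is done by continued fractions. Distinct such fractions differ by at least $q^{-2}$. So the resulting matrix $\widehat Z$ equals $M$ on $I_1\times J_1$, except possibly on $T_1\times T_2$.

\medskip\noindent\textbf{Prune.} Let $\cU\subset\R^{I_1}$ be the column space of $\widehat Z$, and put $\delta(T)=\dim(\cU\cap\R^T)$. Choose $T\subset I_1$ to maximize $\delta(T)-2\kappa|T|$. This function is supermodular, so $T$ can be found in polynomial time \cite{GLS}. Put $I=I_1\setminus T$, and let $\cU_I$ be the restriction of $\cU$ to $I$. We check that $(I,\cU_I)$ is a $(\rho/2)$-hint for $M^T$.

For $T'\subset I$, maximality gives
\[
\dim(\cU_I\cap\R^{T'})=\delta(T\cup T')-\delta(T)\le2\kappa|T'| .
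\]
Thus $\kappa(\cU_I)\le2\kappa$.

On $I_1\setminus T_1$, each vector of $\cU$ agrees with a vector in the column space of $M$. If the first is supported on $T\cup T_1$, the second is supported on $T\cup T_1\cup I_1^c$. Hence
\[
\delta(T)\le\delta(T\cup T_1)\le\delta(T_1)+\kappa(|T|+|T_1|+|I_1^c|).
\]
Comparing with $\delta(T)-2\kappa|T|\ge\delta(T_1)-2\kappa|T_1|$ gives $|T|\le3|T_1|+|I_1^c|$. So $|I^c|\le C\rho/\theta\le\rho/(8\kappa)$.

Finally, the columns of $M_{I\times[n]}$ indexed by $J_1\setminus T_2$ lie in $\cU_I$. There are at most $\rho/(4\kappa)+C\rho/\theta\le\rho/(2\kappa)$ other columns. By \eqref{eq:kappa} for the row space of $M$, erasing them lowers the rank of $M$ by at most $\rho/2$. So the columns of $M_{I\times[n]}$ span at most $\rho/2$ dimensions modulo $\cU_I$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
(a) Put $p_0=p/(C\log n)$ and $\kappa=p_0/(C_1\log^2n)$, rounded to convenient rational numbers. Then $\kappa\ge\kappa(M)\ge1/n$. From $\Omega$ we can simulate $C\log n$ independent $\Ber(p_0)$ subsets of $\Omega$, because the union of that many independent samples has rate at most $p$.

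Let $\rho$ be the least power of two with $\rho\ge\kappa n$. Then $\rho\ge\rank M$, so $([n],\{0\})$ is a $\rho$-hint. Apply Proposition \ref{prop:round} repeatedly, transposing each time. After $O(\log n)$ rounds we hold a $\frac12$-hint $(J,\cV)$ for $M$ or for $M^T$, say for $M$. Every row of $M_{[n]\times J}$ then lies in $\cV$, and $|J^c|<1/\kappa$.

If a subspace has $\kappa(\cV)\le2\kappa$, then its vectors are determined by their values on a $\Ber(p_0)$ set of coordinates, with probability at least $1-n^{-5}$. To see this, rescale by Lemma \ref{lem:scale} and take an orthonormal basis $V$, with $\|V_j\|^2\le8\kappa$. By the matrix Chernoff bound \cite{Tro}, the sampled rows of $V$ fail to have full column rank with probability at most $ne^{-cp_0/\kappa}$.

One fresh sample therefore determines every row of $M_{[n]\times J}$, by solving linear systems. Since $|J^c|<1/\kappa$, this submatrix has the same column space as $M$. One more sample determines the remaining columns in the same way. The total failure probability is less than $1/n$.

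(b) Suppose that $\kappa(M)$ is attained by the column space and the set $T$; otherwise transpose. By Markov's inequality, with probability at least $1/2$ the first column has fewer than $\kappa(M)|T|$ observed entries in $T$. Some nonzero $x$ in the column space is then supported on $T$ and vanishes at these entries. For all small $t$, the matrix $M+txe_1^T$ has the same rank and the same observations as $M$.
\end{proof}

\subsection{The Positive Semidefinite Case}\label{sec:psd}

We use the following theorem of Chen \cite[Theorem 1]{Chen}. If the row and column spaces of an $n\times n$ matrix have leverage scores at most $\lambda$, and $\Omega\sim\Ber(p)$ with $p\ge C\lambda\log^2n$, then with probability at least $1-Cn^{-c}$ this matrix is the unique minimizer of the nuclear norm among matrices with the same entries on $\Omega$.

\begin{proof}[Proof of Theorem \ref{thm:psd}]
(a) The measurements reveal the diagonal and a set of entries that contains a $\Ber(p/2)$ set. Take $\Gamma$ from Lemma \ref{lem:scale} for the range of $M$. Chen's theorem applies to $\Gamma M\Gamma$ with $\lambda=4\kappa(M)$. Suppose $Z\succeq0$ has the same measurements as $M$. Then $\Gamma Z\Gamma$ agrees with $\Gamma M\Gamma$ on the sample, and
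\[
\|\Gamma Z\Gamma\|_*=\tr(\Gamma Z\Gamma)=\tr(\Gamma M\Gamma)=\|\Gamma M\Gamma\|_* .
\]
Hence $Z=M$.

(b) Write $M=XX^T$ with $X$ of full column rank. Let $T$ attain \eqref{eq:kappa}, and put $\delta=\kappa(M)|T|$. Draw a $\Ber(p)$ subset $R$ of $T$ and an independent uniform $j\in T$. We may couple these with the measurements so that $R\setminus\{j\}$ is the set of $i\in T$ whose pair with $j$ is measured.

With probability at least $3/4$ we have $|R|\le\delta/2$. The vectors $Xw$ supported on $T\setminus R$ then form a space of dimension at least $\delta/2$. By \eqref{eq:kappa}, their supports cover at least half of $T$. So with probability at least $3/8$ there is a unit vector $w$ such that $x=Xw$ has $x_j\ne0$ and vanishes at every index measured together with $j$.

Reflect row $j$ of $X$ across $w^\perp$. This preserves the diagonal of $XX^T$ and changes the entry $(i,j)$ by $-2x_ix_j$ for $i\ne j$. No measurement changes. The matrix does change, because $x$ is not a multiple of $e_j$.
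\end{proof}

\section{Examples}\label{sec:examples}

\begin{enumerate}
\item \textbf{A coherent generic matrix.} Let $r\ge2$ and $M_{ij}=\sum_{s=0}^{r-1}2^{-s(i+j)}$. The column space contains the vector $(2^{-i})_i$, so the first leverage score is at least $3/4$. The same is true after deleting any set of rows. Bounds based on incoherence therefore ask for the whole matrix. But $M=XX^T$ with $X$ a Vandermonde matrix, so $\kappa(M)=r/n$. Theorem \ref{thm:main} recovers $M$ from $Cnr\log^3n$ entries.

\item \textbf{Distance geometry.} Take $n\ge d+2$ rational points $z_i\in\R^d$, no $d+2$ of them on a common sphere or hyperplane. The column space of their matrix of squared distances is the range of the matrix with rows $(1,z_i,\|z_i\|^2)$. Any $d+2$ of these rows are independent, so $\kappa=(d+2)/n$. All distances can be computed in polynomial time from $Cnd\log^3n$ random ones, however the points are clustered.

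\item \textbf{Sparse Gaussian sketches.} As in \cite{WSW}, let the entries of the sensing vectors be independent and standard normal with some probability, and zero otherwise. Take this probability to be $2/n$. A constant fraction of the vectors then have exactly one nonzero entry, and a constant fraction have exactly two. Let $M=XX^T$, where any $r$ rows of $X\in\R^{n\times r}$ are independent. If $Cnr\log^2n\le m\le n^2$, then with high probability $m$ such sketches reveal the diagonal and enough random entries for Theorem \ref{thm:psd}(a).

\item \textbf{Sharpness of Theorem \ref{thm:descent}.} Let $p\le1/4$ and $t=\lfloor1/(4p)\rfloor$, with $rt\le n$. Let $M$ consist of $r$ disjoint $t\times t$ blocks of ones. With probability at least $1/2$, at least half of the $rt$ nonzero rows have no observed entry inside their block. Multiplying these rows by a large number changes neither the rank nor the data. No output is accurate for both matrices unless it omits at least $cr/p$ lines.
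\end{enumerate}

\begin{thebibliography}{99}
\bibitem{Bar} F. Barthe. On a reverse form of the Brascamp--Lieb inequality. \emph{Invent. Math.} 134, 1998.
\bibitem{BJ} S. Bhojanapalli and P. Jain. Universal matrix completion. \emph{ICML}, 2014.
\bibitem{CR} E. Cand\`es and B. Recht. Exact matrix completion via convex optimization. \emph{Found. Comput. Math.} 9, 2009.
\bibitem{Cha} M. Charikar. Similarity estimation techniques from rounding algorithms. \emph{STOC}, 2002.
\bibitem{Chen} Y. Chen. Incoherence-optimal matrix completion. \emph{IEEE Trans. Inform. Theory} 61, 2015.
\bibitem{CBSW} Y. Chen, S. Bhojanapalli, S. Sanghavi and R. Ward. Completing any low-rank matrix, provably. \emph{J. Mach. Learn. Res.} 16, 2015.
\bibitem{CCG} Y. Chen, Y. Chi and A. Goldsmith. Exact and stable covariance estimation from quadratic sampling via convex programming. \emph{IEEE Trans. Inform. Theory} 61, 2015.
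\bibitem{CLM} M. Cohen, Y. T. Lee, C. Musco, C. Musco, R. Peng and A. Sidford. Uniform sampling for matrix approximation. \emph{ITCS}, 2015.
\bibitem{DC} L. Ding and Y. Chen. Leave-one-out approach for matrix completion: primal and dual analysis. \emph{IEEE Trans. Inform. Theory} 66, 2020.
\bibitem{Edm} J. Edmonds. Lehman's switching game and a theorem of Tutte and Nash-Williams. \emph{J. Res. Nat. Bur. Standards} 69B, 1965.
\bibitem{FHB} M. Fazel, H. Hindi and S. Boyd. Log-det heuristic for matrix rank minimization with applications to Hankel and Euclidean distance matrices. \emph{American Control Conference}, 2003.
\bibitem{For} J. Forster. A linear lower bound on the unbounded error probabilistic communication complexity. \emph{J. Comput. System Sci.} 65, 2002.
\bibitem{GLS} M. Gr\"otschel, L. Lov\'asz and A. Schrijver. \emph{Geometric Algorithms and Combinatorial Optimization}. Springer, 1988.
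\bibitem{HMRW} M. Hardt, R. Meka, P. Raghavendra and B. Weitz. Computational limits for matrix completion. \emph{COLT}, 2014.
\bibitem{HM} M. Hardt and A. Moitra. Algorithms and hardness for robust subspace recovery. \emph{COLT}, 2013.
\bibitem{HR} I. Haviv and O. Regev. The restricted isometry property of subsampled Fourier matrices. \emph{SODA}, 2016.
\bibitem{HSS} E. Heiman, G. Schechtman and A. Shraibman. Deterministic algorithms for matrix completion. \emph{Random Structures Algorithms} 45, 2014.
\bibitem{Kar} D. Karger. Random sampling and greedy sparsification for matroid optimization problems. \emph{Math. Program.} 82, 1998.
\bibitem{KLLST} J. Kelner, J. Li, A. Liu, A. Sidford and K. Tian. Matrix completion in almost-verification time. \emph{FOCS}, 2023.
\bibitem{KTT} F. Kir\'aly, L. Theran and R. Tomioka. The algebraic combinatorial approach for low-rank matrix completion. \emph{J. Mach. Learn. Res.} 16, 2015.
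\bibitem{KS} A. Krishnamurthy and A. Singh. Low-rank matrix and tensor completion via adaptive sampling. \emph{NIPS}, 2013.
\bibitem{KRT} R. Kueng, H. Rauhut and U. Terstiege. Low rank matrix recovery from rank one measurements. \emph{Appl. Comput. Harmon. Anal.} 42, 2017.
\bibitem{LMCC} Y. Li, C. Ma, Y. Chen and Y. Chi. Nonconvex matrix factorization from rank-one measurements. arXiv:1802.06286.
\bibitem{McR} A. McRae. Phase retrieval and matrix sensing via benign and overparametrized nonconvex optimization. arXiv:2505.02636.
\bibitem{PBN} D. Pimentel-Alarc\'on, N. Boston and R. Nowak. A characterization of deterministic sampling patterns for low-rank matrix completion. \emph{IEEE J. Sel. Top. Signal Process.} 10, 2016.
\bibitem{SST} N. Srebro, K. Sridharan and A. Tewari. Smoothness, low noise and fast rates. \emph{NIPS}, 2010.
\bibitem{Tro} J. Tropp. User-friendly tail bounds for sums of random matrices. \emph{Found. Comput. Math.} 12, 2012.
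\bibitem{WZZ} S. Wang, T. Zhang and Z. Zhang. Adjusting leverage scores by row weighting: a practical approach to coherent matrix completion. Preprint, 2014.
\bibitem{WSW} C. White, S. Sanghavi and R. Ward. The local convexity of solving systems of quadratic equations. arXiv:1506.07868.
\end{thebibliography}

\section{Appendix}

\subsection{Proofs for \S\ref{sec:tools}}

\subsubsection{Proof of Lemma \ref{lem:scale}}

Assume $\cV\ne\{0\}$, so that $\kappa\ge1/n$, and let the columns of $X$ be a basis of $\cV$. Start with $\Gamma=I$. While some leverage score $\lambda_j$ of $\Gamma\cV$ exceeds $4\kappa$, halve $\Gamma_{jj}$. This multiplies $\det(X^T\Gamma^2X)$ by $1-\frac34\lambda_j\le e^{-3\kappa}$.

After $t$ steps we have $\Gamma_{jj}=2^{-t_j}$ with $\sum_jt_j=t$. Choose a basis $\mathcal B$ from the rows of $X$ greedily, in order of increasing $t_j$. For each $s\ge1$, put $T_s=\{j:t_j\ge s\}$. Then
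\[
|\mathcal B\cap T_s|=\dim(\cV\cap\R^{T_s})\le\kappa|T_s| .
\]
Summing over $s$ gives $\sum_{j\in\mathcal B}t_j\le\kappa t$. By Cauchy--Binet, $\det(X^T\Gamma^2X)\ge c_X4^{-\kappa t}$, where $c_X$ is the smallest nonzero squared maximal minor of $X$. Hence $t\le\kappa^{-1}\log(\det(X^TX)/c_X)$. For rational $X$ this is polynomial in the input size. \qed

\subsubsection{Proof of Lemma \ref{lem:sample}}

Consider first the deterministic case. The matrix with entries $\Delta_{ij}^2=\langle U_i\otimes U_i,U'_j\otimes U'_j\rangle$ has nuclear norm at most $ab$. Hence $\big|\|P_\Omega\Delta\|_F^2-p\|\Delta\|_F^2\big|\le\Lambda ab$. Also $|\Omega|\le pn^2+n\Lambda\le2pn^2$.

In the random case, the bound on $|\Omega|$ follows from Chernoff's inequality. By homogeneity we may assume $ab+\theta_0\|K\|_F^2\le1$. Then $a\le1$, because $a\le b$, and $|\Delta_{ij}|\le2$. Fix a power of two $t\in[1/(2n),2]$. We show that $\Delta$ can be described, to within $t/4$ in every entry, by $O(t^{-2}\log n)$ bits. The decoder will depend only on $V$ and $t$.

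\medskip\noindent\textbf{The term $UU'^T$.} We use the sign sketches of \cite{Cha}. Let $g_1,g_2,\dots$ be independent standard Gaussian vectors. For each row $u$ of $U$ or $U'$ with $a\|u\|^2\ge(t/8)^2$, record its position, its norm to within $t/100$, the number
\[
k_u=\lceil Ca\|u\|^2t^{-2}\log n\rceil,
\]
and the signs of $\langle g_s,u\rangle$ for $s\le k_u$. Each recorded row has $k_u\ge c\log n$. So the total number of bits is $O(\sum_uk_u)=O(ab\,t^{-2}\log n)$.

An entry that involves an unrecorded row is less than $t/8$ in absolute value, and we decode it as $0$. For recorded rows $u,u'$, let $\xi$ be the average product of their first $\min(k_u,k_{u'})$ signs. Then
\[
\langle u,u'\rangle=\|u\|\|u'\|\sin(\tfrac\pi2\mathbb E\xi),\qquad
\min(k_u,k_{u'})\ge C\|u\|^2\|u'\|^2t^{-2}\log n .
\]
By Hoeffding's inequality, some choice of the $g_s$ gives $|\xi-\mathbb E\xi|\le t/(20\|u\|\|u'\|)$ for all pairs at once. We decode using $\xi$ and the recorded norms. The error is at most $(\pi/40+3/100)t\le t/8$.

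\medskip\noindent\textbf{The term $KV^T$.} For each $i$ run the perceptron algorithm. Start with $w=0$. While some $j$ has $|\langle K_i-w,V_j\rangle|>t/8$, add $\pm tV_j/(8\theta_0)$ to $w$, with the sign of this inner product. Each step lowers $\|K_i-w\|^2$ by at least $t^2/(64\theta_0)$. So there are at most $64\theta_0\|K\|_F^2/t^2$ steps in total, and each is recorded with $O(\log n)$ bits. They determine $KV^T$ to within $t/8$.

\medskip\noindent\textbf{Counting.} Let $Q$ be the set of entries where the decoded matrix is at least $3t/4$ in absolute value. Then
\[
\{|\Delta_{ij}|\ge t\}\subset Q\subset\{|\Delta_{ij}|\ge t/2\},
\]
and $Q$ belongs to a fixed family of $\exp(Ct^{-2}\log n)$ sets. For a fixed set, $|Q\cap\Omega|<p|Q|/2$ has probability at most $e^{-p|Q|/8}$. Take a union bound over the family and over $t$. With the stated probability, for all $\Delta$ and $t$,
\[
p\,\#\{|\Delta_{ij}|\ge t\}\le2\,\#\{(i,j)\in\Omega:|\Delta_{ij}|\ge t/2\}+Ct^{-2}\log n .
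\]
Multiply by $4t^2$ and sum over the $O(\log n)$ values of $t$. The entries smaller than $1/n$ contribute at most $1$ to $\|\Delta\|_F^2$. We obtain
\[
p\|\Delta\|_F^2\le p+\tfrac{128}3\|P_\Omega\Delta\|_F^2+C\log^2n,
\]
which proves \eqref{eq:good}. \qed

\subsubsection{Proof of Lemma \ref{lem:trim}}

For $S=\diag(s_i)$ and $T=\diag(t_j)$ with entries in $(0,1]$, define
\[
g(S,T)=\min\big\{\|SG_1T\|_*+\sqrt k\|SK_1\|_F\ :\ G=G_1+K_1V^TT_0\big\}.
\]
This function is continuous. Choose $S,T$ to minimize
\[
\log(k+g(S,T))-\frac1\beta\sum_i\log s_i-\frac1\beta\sum_j\log t_j .
\]
A minimizer exists, since the objective tends to infinity when an entry tends to zero. For the optimal decomposition put $K=SK_1$, and write $SG_1T=UU'^T$ with $\|U\|_F^2=\|U'\|_F^2=\|SG_1T\|_*$. Thus $g=\|U\|_F^2+\sqrt k\|K\|_F$.

For any other $S',T'$,
\[
g(S',T')\le\tfrac12\|S'S^{-1}U\|_F^2+\tfrac12\|T'T^{-1}U'\|_F^2+\sqrt k\|S'S^{-1}K\|_F,
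\]
with equality at $(S,T)$. So $(S,T)$ also minimizes the objective with $g$ replaced by this smooth upper bound. Differentiating in $\log s_i$ and $\log t_j$ gives
\[
\|U_i\|^2+\frac{\sqrt k\|K_i\|^2}{\|K\|_F}\le\frac{k+g}\beta,\qquad\|U'_j\|^2\le\frac{k+g}\beta,
\]
with equality when $s_i<1$ and when $t_j<1$, respectively. In each family the left sides sum to at most $g$. Hence each of $S,T$ has at most $\beta$ entries below $1$.

It remains to prove $g\le2\sqrt k\|\widetilde G\|_F$. Put $T_*=T_0T$. The matrix $I-V^TT_*^2V$ is positive semidefinite, with trace at most $\theta_0(\beta+\beta_0)\le k/2$. So at most $k$ eigenvalues of $V^TT_*^2V$ are below $1/2$. Let $O$ hold orthonormal eigenvectors for the other eigenvalues, and let $\Pi$ be the orthogonal projector onto the range of $T_*VO$. Then $\widetilde G(I-\Pi)$ has rank at most $2k$, and
\[
\widetilde G\Pi=K'O^TV^TT_*\qquad\text{with}\quad\|K'\|_F\le\sqrt2\|\widetilde G\Pi\|_F .
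\]
Since $S$ and $T$ are invertible, this splitting of $\widetilde G$ is admissible in the definition of $g$. It gives
\[
g\le\sqrt{2k}\,\big(\|\widetilde G(I-\Pi)\|_F+\|\widetilde G\Pi\|_F\big)\le2\sqrt k\|\widetilde G\|_F .
\]
For the final assertion, fix $S=I$ and minimize over $T$ only. \qed

\subsection{Proofs for \S\ref{sec:exact}}

\subsubsection{Proof of Lemma \ref{lem:block}}

Write $X=G_0+K_0V^TT_0$, where $\rank G_0\le k$ and $T_0$ erases the zeroed columns.

\medskip\noindent\textbf{Columns.} Scale so that $\tau=1/n$. Apply Lemma \ref{lem:trim} to $X$ with $S=I$, $\beta_0=hk$ and $\beta=48hk$. Each row of $\widetilde G=XT$ has at most $h$ entries larger than $1/n$ in absolute value, and
\[
\widetilde G_{ij}^2\le2\|U_i\|^2\nu/\beta+2\theta_0\|K_i\|^2 .
\]
Using $\theta_0\le k/(2\beta)$ and $\nu^2\le2k^2+8k\|\widetilde G\|_F^2$, we find
\[
\|\widetilde G\|_F^2\le1+2h\Big(\frac{\nu^2}\beta+\frac{\theta_0\nu^2}k\Big)\le1+\frac{3h\nu^2}\beta\le1+\frac k8+\frac12\|\widetilde G\|_F^2 .
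\]
Thus $\|\widetilde G\|_F^2\le3k$. Now undo the scaling. There is a set $T_2$ of at most $48hk$ columns outside which $X$ has Frobenius norm at most $\sqrt{3k}\,n\tau$. Only the hypothesis on rows was used here.

\medskip\noindent\textbf{Approximate rank.} Let $E$ be the diagonal projector that erases $T_2$ and the zeroed columns, at most $49hk$ in all. Since $\tr(I-V^TEV)\le k/2$, at most $k$ eigenvalues of $V^TEV$ are below $1/2$. Let $V_1=VO$, where $O$ holds orthonormal eigenvectors for the other eigenvalues. Then $X=G'+K'V_1^TT_0$ with $\rank G'\le2k$. Put
\[
\Xi=EV_1(V_1^TEV_1)^{-1}V_1^TT_0 .
\]
Then $\|\Xi\|_{op}\le\sqrt2$ and $V_1^TT_0(I-\Xi)=0$. So $X_0:=X(I-\Xi)$ has rank at most $2k$, and
\[
\|X-X_0\|_F=\|XE\,\Xi\|_F\le\sqrt{6k}\,n\tau .
\]

\medskip\noindent\textbf{Rows.} Each column of $X_0$ has at most $h$ entries larger than $3\sqrt k\,n\tau$ in absolute value. Apply the first step to $X_0^T$, with $d=0$ and with $2k$ in place of $k$. Outside a set $T_1$ of at most $96hk$ rows, the entries of $X_0$ are at most $3\sqrt6\,kn^2\tau$ in absolute value. There the entries of $X$ are at most $10kn^2\tau$. The same bound holds outside the columns $T_2$, which proves the lemma. \qed

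\subsubsection{Running Time of Algorithm \ref{alg}}\label{sec:time}

We may assume that $1/\theta$ is polynomial in $n$, as it is in Proposition \ref{prop:round}. If the columns of $Q$ form a rational basis of $\cV^\perp\subset\R^{2n}$, then
\[
B=Q\big(Q^T(D+W)Q\big)^{-1}Q^T .
\]
The projector $VV^T$ is also rational, so all the tests use rational arithmetic.

By \eqref{eq:psi}, the numbers $\log(D_{jj}/\eta)$ and $\log\|I+\widetilde W\|_{op}$ stay polynomially bounded. Compressing $W$ to $\cV^\perp$ changes neither feasibility nor $B$ nor $\Psi$, and afterwards $\|W\|_{op}\le\|D\|_{op}\|\widetilde W\|_{op}$. The same applies to any $W'$ that does at least as well as $W$ in the semidefinite program. That program may therefore be restricted to a ball whose radius has polynomially many bits. It has an explicit interior point, namely $Z=P_\Omega(y)$ with $W$ a large multiple of $I$. The ellipsoid method \cite{GLS} finds a feasible point within $1/2$ of the optimum in polynomial time.

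Round this point to a fixed grid whose mesh has polynomially many bits. In doing so, move $Z$ toward $P_\Omega(y)$ and add a small multiple of $I$ to $W$. This preserves feasibility and changes the objective by less than $1/2$, so bit lengths do not grow from step to step. They do not grow between the rounds of Theorem \ref{thm:main} either, because every hint has entries of $O(\log q)$ bits.

\end{document}
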